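# Four-Dimensional Hypervolume in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hypervolume indicator of $n$ points in $\mathbb{R}_{\ge0}^d$ is the volume of the region that they dominate. We show that in four dimensions it can be computed deterministically in $O(n\log^8 n)$ time. The same bound holds for the volume of a union of arbitrarily oriented orthants inside a box, and of a union of unit hypercubes. To our knowledge this is the first near-linear algorithm in any dimension above three. The best previous bound was $O(n^{4/3}\,\mathrm{polylog}\,n)$ (Chan, 2013).

For every constant $d\ge5$ we obtain $O(n^{\lfloor 4d/3\rfloor/4+\varepsilon})$ time, which improves Chan's exponent $d/3$ whenever $d$ is not a multiple of three. In five dimensions our exponent is $3/2$. We also prove that the five-dimensional problem is at least as hard as counting triangles in a graph with $\Theta(n)$ edges. Hence near-linear time ends at $d=4$ unless triangles can be counted in near-linear time. Moreover, the exponent $3/2$ is optimal for combinatorial algorithms under the Boolean matrix multiplication conjecture.

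## 1 Introduction

In the hypervolume problem we are given a set $P$ of $n$ points with non-negative coordinates, and we must compute the volume of the union of the boxes $[0,p_1]\times\dots\times[0,p_d]$, $p\in P$. This number is a standard measure of the quality of a solution set in multi-objective optimization [17]; see [11] for a survey. The problem is also a much-studied special case of Klee's measure problem, in which the boxes are arbitrary. Throughout, $d$ is a constant and $\varepsilon$ is any fixed positive number.

In two and three dimensions the complexity is $\Theta(n\log n)$ [3]. In higher dimensions the general algorithm of Overmars and Yap [14] takes $O(n^{d/2}\log n)$ time. Bringmann [4] obtained the exponent $(d+2)/3$, and Yıldız and Suri [16] obtained $(d-1)/2$. Chan [7] improved both to $d/3$, which is the best bound known to us for every $d\ge4$. In the other direction, Klee's measure problem in $\mathbb{R}^d$ reduces to the hypervolume problem in $\mathbb{R}^{2d}$ [5]. So the conditional lower bounds for three-dimensional boxes [6, 12] apply from $d=6$ on.

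These results leave open where near-linear time ends: in dimension three, four or five. We show that the four-dimensional problem can be solved in near-linear time, and that the five-dimensional problem is as hard as triangle counting. We also lower the exponent in all higher dimensions that are not multiples of three. See Table 1.

| Ref. | $d=4$ | $d=5$ | $d=6$ | $d=7$ | $d=8$ |
|---|---|---|---|---|---|
| [14] | 2 | 5/2 | 3 | 7/2 | 4 |
| [4] | 2 | 7/3 | 8/3 | 3 | 10/3 |
| [16] | 3/2 | 2 | 5/2 | 3 | 7/2 |
| [7] | 4/3 | 5/3 | 2 | 7/3 | 8/3 |
| New | **1** | **3/2** | 2 | **9/4** | **5/2** |

*Table 1. Exponents of $n$ in the running time. Logarithmic factors and factors $n^\varepsilon$ are omitted.*

Our plan resembles that of Nekrich's linear-space data structure for four-dimensional dominance reporting [13]. That structure keeps a shallow cutting in every node of a tree. Each cell is described in its own rank space, so its cost is governed by its own conflict list. Containment between cells of adjacent nodes is then used to translate one description into the next. We aim to save time instead of space, and we must overcome two obstacles.

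First, a union of orthants in $\mathbb{R}^4$ can have $\Theta(n^2)$ vertices, and linear-size shallow cuttings do not exist there. We therefore put an orthant into the conflict list of a box only if one of its *edges* crosses the box. We show that the boundary of the union can be covered by a nested family of boxes such that every axis-parallel line meets only poly-logarithmically many of them.

Second, the rank space of a box must account for all the orthants that meet the box without being in its conflict list. Inside the box these orthants have at most two sides. Leaving such orthants in the cells is an idea of Bringmann [4], and Chan [7] showed how to compress them by symbolic integration. However, each such compression multiplies the number of terms by a constant, so it cannot be applied on every level of a tree. We combine it with fractional cascading [8] to obtain a description that passes from a box to a contained box without growing in this way.

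Section 2 fixes the notation. The four-dimensional algorithm is given in Section 3, higher dimensions are treated in Section 4, and the hardness result is proved in Section 5. We work on the real RAM. If the input consists of word-size integers, the word RAM suffices. We have not tried to reduce the logarithmic factors, and the hidden constants are large.

## 2 Preliminaries

We solve a slightly more general problem. An *orthant* is a product of $d$ half-lines, and it has one of $2^d$ orientations. Given $n$ orthants and a bounding box, we compute the volume of the part of the box that lies in no orthant. This also gives the volume of a union of unit hypercubes, because each hypercube overlaps at most $2^d$ cells of the unit grid and agrees with an orthant inside each of them.

**Rank Space.** The facets of the orthants cut every axis of the bounding box into at most $N=n+1$ intervals. After sorting, and padding with intervals of length zero, we identify these intervals with $[N]=\{1,\dots,N\}$. Their lengths define a product measure on $[N]^d$.

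From now on a *box* is a product of intervals of integers, and an orthant is a product of non-empty prefixes and suffixes of $[N]$. The *apex* of an orthant is the point whose coordinates are the last elements of its prefixes and the first elements of its suffixes. A *cut* is the gap between two consecutive integers on an axis. The cuts of an orthant or a box are the cuts that bound it. A cut is *inside* an interval if both adjacent integers belong to the interval.

**Conflicts.** Let an orthant $o$ meet a box $B=B_1\times\dots\times B_d$. The *support* of $o$ in $B$ is the set of coordinates $j$ such that $o$ has a cut inside $B_j$. If $j$ is in the support, then the $j$-th coordinate of the apex lies in $B_j$. Otherwise the $j$-th factor of $o$ contains $B_j$.

We say that $o$ *conflicts* with $B$ if it meets $B$ and its support has at least three elements. A box is *covered* if it is contained in a single orthant. Supports can only shrink when we pass to a smaller box.

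**Box Trees.** A *box tree* is a rooted tree of constant degree whose nodes are boxes. The root is $[N]^d$, and the children of a node partition it. The tree is *complete* if every leaf is covered or has no conflicts. The *size* of the tree is the number of nodes plus the number of conflicting orthant–node pairs.

**Terms.** A *term* is a function of a constant number of variables $x_i\in[m]$ that is a product of a constant number of factors of two kinds:

- a factor $h(x_i)$, where $h$ is an array of numbers;
- the indicator of a condition $f(x_i)\le f'(x_j)$, where $f$ and $f'$ are monotone integer arrays, each non-increasing or non-decreasing.

The following lemma is a discrete form of Chan's integration lemma [7]. Its proof is included in Appendix A.

**Lemma 1.** *Let $F$ be a sum of $O(1)$ terms. After $O(m\log m)$ preprocessing, the sum of $F$ over any box can be computed in $O(1)$ time.*

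## 3 Four Dimensions in Near-Linear Time

We first construct a complete box tree of near-linear size. Then we show that a complete box tree in any dimension yields the volume in time nearly linear in its size.

**Cuttings for Lines.** Consider a set of orthants in an $s$-dimensional box. Suppose that every axis of the box is divided into at most $g$ intervals, called *slabs*, where $g\ge2$. We build a balanced binary tree on the slabs of each axis. The union of the slabs below a node of this tree is a *canonical interval*.

The *cutting tree* is defined from the top down, and its nodes are products of canonical intervals. A node $B$ is a leaf if it is covered or meets no orthant. Otherwise we take an orthant that meets $B$, and let $U$ be the union of all orthants with the same orientation. After reflecting axes we may assume that $U$ is closed upward.

The highest corner of $B$ is in $U$. The lowest corner is not, since an orthant of this orientation containing it would cover $B$. Walk from the lowest corner to the highest along edges of $B$. We find a direction $j$ and two corners that differ only in coordinate $j$, exactly one of which is in $U$. If $B_j$ is a single slab, then $B$ is a leaf. Otherwise we split $B_j$ into its two canonical subintervals, which gives the two children of $B$.

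This rule splits a coordinate only when the other coordinates almost determine it. It is related to an observation of Engel et al. [10]: a weak antichain in $\mathbb{Z}^s$ can be divided into $s$ parts such that the $j$-th part projects injectively along the $j$-th axis.

**Lemma 2.** *The cutting tree has height $O(\log g)$. Every axis-parallel line meets $O(\log^s g)$ leaves and $O(\log^{s+1}g)$ nodes.*

*Proof.* Each coordinate is split at most $\lceil\log g\rceil$ times on a path, which bounds the height. Let $\ell$ be a line in direction $j$. The nodes that meet $\ell$ form a subtree, and this subtree branches only at nodes that are split in direction $j$. It suffices to show that $\ell$ meets $O(\log^s g)$ such nodes $B$.

For $i\ne j$, the interval $B_i$ is canonical and contains the $i$-th coordinate of $\ell$. Hence there are $O(\log^{s-1}g)$ possibilities for the projection of $B$ along $\ell$. Fix one of them. The two corners that caused the split lie on one of the at most $2^{s-1}$ lines in direction $j$ through the corners of this projection. There are $2^s$ choices of $U$, and on each of these lines membership in $U$ changes at no more than one cut. So one of $O(1)$ fixed cuts is inside $B_j$. Each cut is inside $O(\log g)$ canonical intervals. Since distinct nodes are distinct boxes, the bound follows. ∎

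**Base Structure.** We apply this construction in $[N]^4$, with every slab a single integer.

**Lemma 3.** *For $d=4$, a complete box tree of height $O(\log n)$ and size $O(n\log^5n)$ can be constructed in $O(n\log^8n)$ time.*

*Proof.* We build the cutting tree, but we also stop at every node that has no conflicts. The chosen interval $B_j$ is never a single slab, because two corners differ in coordinate $j$. Hence the tree is complete.

If an orthant conflicts with $B$, then three coordinates of its apex lie in the corresponding intervals of $B$. Therefore one of the four axis-parallel lines through the apex meets $B$. By Lemma 2, each orthant conflicts with $O(\log^5n)$ nodes. Every internal node has a conflict, so the size is $O(n\log^5n)$.

The conflict list of a node is obtained by scanning the list of its parent. To decide whether a node is covered, and to find $j$, we test its 16 corners against the 16 unions $U$. Each test is a dominance emptiness query. A range tree [2] answers such a query in $O(\log^3n)$ time after $O(n\log^3n)$ preprocessing. ∎

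**Rank Space of a Box.** In the rest of this section $d$ is any constant. Let $B$ be a box. A *staircase* on a pair of coordinates $\{a,b\}$ is a union of equally oriented quadrants in the $(a,b)$-plane. We keep one staircase, possibly empty, for every pair and every orientation. Thus there are $q=4\binom d2$ staircases. A point *avoids* a staircase if its projection is not in it.

A *grid* $\Gamma$ divides every side of $B$ into intervals, and $|\Gamma|$ is the total number of intervals. We refer to an interval by its rank on its axis. For a staircase $\sigma$ on $\{a,b\}$, a rectangle $I\times J$ of the grid is *free* if it is disjoint from $\sigma$, *full* if it is contained in $\sigma$, and *crossed* otherwise.

When we discuss a single staircase, we reflect the axes so that it is closed upward. Then there are non-increasing *threshold arrays* $\alpha\le\beta$ such that the rectangle with ranks $(x_a,x_b)$ is

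- free if $x_b<\alpha(x_a)$;
- crossed if $\alpha(x_a)\le x_b<\beta(x_a)$;
- full otherwise.

Arrays $\alpha',\beta'$ are defined in the same way with the two axes exchanged. We will use the following consequence of monotonicity.

$(*)$ If a rectangle is not free, then every rectangle strictly above it and strictly to its right is full.

The *load* of an interval with respect to $\sigma$ is the number of crossed rectangles that have this interval as a side. The grid is *balanced* if all loads are at most $D=4q+4$.

Let $X$ be a non-empty set of coordinates. An *$X$-cell* is a product $c$ of grid intervals, one for each coordinate in $X$. Let $F_X(c)$ be the measure of the points of $c$ that avoid all staircases on pairs contained in $X$. The *graph* of $c$ has vertex set $X$, and it has an edge $\{a,b\}$ if some staircase on $\{a,b\}$ crosses the projection of $c$. The cell is *connected* if its graph is connected.

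If the projection of $c$ is full for some staircase on a pair in $X$, then $F_X(c)=0$. Otherwise the staircases between different components of the graph exclude nothing, and

$$F_X(c)=\prod_{Y}F_Y(c_Y).\tag{1}$$

Here $Y$ ranges over the components, and $c_Y$ is the projection of $c$ onto $Y$.

A *summary* of $B$ consists of a balanced grid, all threshold arrays, and the values $F_X(c)$ for all $X$ and all connected $X$-cells $c$. A connected cell can be generated from one interval by following a spanning tree of its graph, with $O(1)$ choices per edge. Hence there are $O(|\Gamma|)$ connected cells, and they can be listed in $O(|\Gamma|)$ time. The staircases themselves are not stored; they can be much larger than $\Gamma$.

**Lemma 4.** *Given a summary, after $O(|\Gamma|\log n)$ preprocessing we can compute, for any $X$, the sum of $F_X$ over any box of $X$-cells in $O(1)$ time.*

*Proof.* By Lemma 1 it suffices to write $F_X$ as a sum of $O(1)$ terms in the ranks of the intervals. For each staircase on a pair $\{a,b\}\subseteq X$ we distinguish the following disjoint cases. Either the rectangle is free, or it is crossed and

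$$x_b=\alpha(x_a)+t,\qquad x_a=\alpha'(x_b)+t'$$

for a particular pair $0\le t,t'<D$. Since the grid is balanced, the only other possibility is a full rectangle, and then $F_X=0$. Each case is a conjunction of conditions allowed in a term.

Fix a case for every staircase; there are $O(1)$ combinations. The graph of the cell is now fixed, and the rank at either end of an edge determines the rank at the other end. So each factor $F_Y(c_Y)$ in (1) is a function of a single rank. This function can be tabulated from the summary, with value zero at ranks that are inconsistent with the chosen cases. The product of these factors and the conditions is a term. ∎

The next lemma lets us move to a smaller rank space. Its output is again a summary, with the same constant $D$, so it can be applied any number of times.

**Lemma 5.** *Given a summary with grid $\Gamma$ and a set of $k$ cuts of $\Gamma$, we can compute in $O(|\Gamma|\log n)$ time a summary of the same box and staircases whose grid contains these cuts and has $O(k+1)$ intervals.*

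*Proof.* We start with the grid defined by the $k$ cuts and add cuts of $\Gamma$ until the grid is balanced, as in fractional cascading [8].

An interval of the current grid is *atomic* if it is an interval of $\Gamma$. An atomic interval $I$ always has load at most $D$. Indeed, if $I$ is a side of some crossed rectangles of $\Gamma$, then every current crossed rectangle with side $I$ contains one of them. Otherwise the load of $I$ is at most one.

Suppose that an interval $I$ has load $t>D$ with respect to $\sigma$. Let $I\times J_1,\dots,I\times J_t$ be its crossed rectangles in increasing order, and let $r=\lceil t/2\rceil$. Let $I^*$ be the first interval of $\Gamma$ in $I$ such that $I^*\times J_r$ is not free. We cut $I$ on both sides of $I^*$. The part to the left of $I^*$ is free with $J_1,\dots,J_r$. By $(*)$, the part to the right is full with $J_{r+1},\dots,J_t$. Thus both parts have load at most $(t+1)/2$ with respect to $\sigma$, and $I^*$ is atomic.

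To count these steps, define the potential as the sum of $\max(0,\text{load}-D/2)$ over all staircases and all non-atomic intervals on their axes. By $(*)$, a staircase crosses at most one rectangle on each diagonal of the grid. Hence the initial potential is $O(k+1)$.

Consider one new cut that divides an interval $I$ into $I_1$ and $I_2$, and any staircase that uses this axis. If $I\times J$ is not crossed, then neither of its two parts is crossed. By $(*)$, both parts are crossed for at most one $J$. So the loads of $I_1$ and $I_2$ are each at most the load of $I$, and their sum exceeds it by at most one. Therefore $I_1$ and $I_2$ together contribute no more to the potential than $I$ did. On the other axis, at most one load increases, and it increases by one.

A step makes at most two cuts, so these increases add at most $2q$ to the potential. The contribution of $I$ for $\sigma$ falls from $t-D/2$ to at most $t+1-D$, a drop of at least $D/2-1=2q+1$. Hence every step decreases the potential, and there are $O(k+1)$ steps.

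We keep the current cuts in search trees that support rank and selection. Loads, the interval $I^*$, and the intervals whose loads increase are then found from the old threshold arrays in $O(\log n)$ time per step. The new threshold arrays are found in the same way. Finally, every connected cell of the new grid is a box of old cells, so its value is given by Lemma 4. ∎

**Computing the Volume.** We now pass summaries from the root of a box tree to its leaves.

**Lemma 6.** *Given a complete box tree of size $Z$ and height $h\ge1$, the volume outside all orthants can be computed in $O((n+Zh)\log n)$ time.*

*Proof.* An orthant *retires* at a node $B$ if it meets $B$, does not conflict with $B$, and either $B$ is the root or the orthant conflicts with the parent of $B$. At this moment we choose a pair of coordinates that contains its support, and we add its projection to the appropriate staircase on that pair. A child inherits the staircases of its parent.

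Inside $B$, the retired orthant coincides with the cylinder over this quadrant. So a point of any node avoids all staircases of that node exactly when it lies in no orthant outside the conflict list. At a leaf without conflicts, these are the points outside all orthants. At a covered leaf no point avoids the staircases. Hence it suffices to compute a summary of every leaf, apply Lemma 4 with all $d$ coordinates, and add the results.

The *required cuts* of a node are those cuts inside it that belong to a conflicting orthant or to a descendant of the node. We maintain the invariant that the grid of a node contains its required cuts. At the root we use the grid of all cuts. No rectangle is crossed, so this summary is immediate.

We move from a node $B$ to a child $C$ in three steps.

1. We delete the intervals outside $C$. This is possible because the cuts of $C$ inside $B$ are required in $B$. The grid stays balanced, and the values of the remaining cells do not change.
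2. We add the quadrants of the orthants that retire at $C$. Their cuts inside $C$ were required in $B$, so each rectangle is either contained in a new quadrant or disjoint from all new quadrants on its pair. No rectangle becomes crossed. The grid stays balanced, and every connected cell was connected before. The value of such a cell becomes zero if one of its projections is now full, and is unchanged otherwise. The threshold arrays are updated by a scan.
3. We apply Lemma 5 with the required cuts of $C$, all of which were required in $B$.

Let $k_B$ be the number of conflicts of $B$ plus the number of nodes in its subtree. The grid of a non-root node has $O(k_B)$ intervals, so all its children are processed in $O(k_B\log n)$ time. The root takes $O(n\log n)$ time. Since $\sum_Bk_B=O(Zh)$, the lemma follows. ∎

Lemmas 3 and 6 give our main result.

**Theorem 7.** *The hypervolume indicator of $n$ points in $\mathbb{R}^4$ can be computed deterministically in $O(n\log^8n)$ time. The same holds for the volume of a union of $n$ orthants inside a box, and for the volume of a union of $n$ axis-parallel unit hypercubes in $\mathbb{R}^4$.*

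## 4 Higher Dimensions

Let $d\ge5$ and $\rho=\lfloor4d/3\rfloor/4$. By Lemma 6 we only need a small complete box tree. A conflicting orthant no longer determines a line that meets the box. We therefore apply Lemma 2 to three coordinates at a time, and we choose these coordinates separately in every node.

Fix a small constant $\eta>0$ and put $\kappa=(1-2^d\eta)/\rho$, so that $\eta\le\kappa\le1$. Then fix a large constant $g$.

**Steps.** Consider a node $B$ that has conflicts. Below, $S$ ranges over the sets of at least three coordinates. Let $m_S$ be the number of orthants whose support in $B$ is exactly $S$. For every $S$ with $m_S>0$ and every $j\in S$, we sort the cuts of these orthants on axis $j$ and select every $\lceil m_S/g\rceil$-th one. The selected cuts divide each side of $B$ into at most $2^dg$ slabs. For $j\in S$, at most $m_S/g$ orthants with support $S$ have a cut inside any one slab of axis $j$.

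The children of $B$ are produced by one of two kinds of steps.

- A *slab step* on a coordinate $j$ divides $B$ according to the slabs of axis $j$.
- A *triple step* on a set $T$ of three coordinates projects the orthants with support exactly $T$ onto $T$ and builds their cutting tree. The children of $B$ are the prisms over the leaves of this tree. A prism over a covered leaf is covered, and we make it a leaf of the box tree.

Children without conflicts are leaves too. A node has at most $1/\tau$ children, where $\tau=(2^dg)^{-3}$. Let $\lambda=O(\log^3g)$ be the bound of Lemma 2 on the number of leaves met by a line.

For a child $C$, consider the fraction of the $m_S$ orthants with support $S$ that meet $C$ and still have support $S$ in $C$. This fraction is zero if $m_S=0$. Let $f_S(C)$ be the maximum of this fraction and $\tau$. Given non-negative weights $w_S$ with sum one, put

$$P(C)=\prod_S f_S(C)^{w_S}.$$

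**Choosing a Step.** Every step has a *core* $K$. The core of the slab step on $j$ is $\{j\}$. For a triple step on $T$ and $j\in T$, let $a_j$ be the total weight of the sets $S$ with $S\cap T=\{j\}$. If some $a_j$ is at least the sum of the other two, we choose one such $j$, and the core is $T\setminus\{j\}$. Otherwise the core is $T$. Define

$$\chi_K(S)=\begin{cases}\min(1,|S\cap K|)&\text{if }|K|\le2,\\ \min(1,|S\cap K|/2)&\text{if }|K|=3.\end{cases}$$

The *gain* of the step is $\sum_Sw_S\chi_K(S)$.

**Lemma 8.** *If a step has gain at least $\kappa$, then $\sum_CP(C)^{1/\kappa}\le\lambda+1$.*

*Proof.* Call a function $y$ from the children to $(0,1]$ *light* if $\sum_Cy(C)\le\lambda+1$. Raising fractions to $\tau$ adds at most one to each of the sums below, because there are at most $1/\tau$ children.

In a slab step on $j$, the function $f_S$ is light whenever $j\in S$. The total weight of these sets is the gain.

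In a triple step on $T$, the function $f_S$ is light whenever $|S\cap T|\ge2$. Indeed, two coordinates of an apex define a line in the space of $T$, and the orthant can keep its support only over leaves met by this line. Similarly, if $S\cap T=\{i\}$ and $S'\cap T=\{j\}$ with $i\ne j$, then $f_Sf_{S'}$ is light. In this case the line is defined by a pair of orthants, one with each support.

We pair up the weight of sets that meet $T$ in different single coordinates, dividing weights when necessary. Write $T=\{1,2,3\}$. If, say, $a_1\ge a_2+a_3$, we can form pairs of total weight $a_2+a_3$. If no such inequality holds, we pair weight $(a_1+a_2-a_3)/2$ between coordinates 1 and 2, and symmetrically for the other two pairs. The total is then $(a_1+a_2+a_3)/2$. In both cases, adding the weight of the sets with $|S\cap T|\ge2$ gives exactly the gain.

Since all $f_S\le1$, for either kind of step we obtain $P\le\prod_ty_t^{e_t}$, where the $y_t$ are light and the exponents $e_t\ge0$ sum to the gain. Lowering the exponents until they sum to $\kappa$ preserves this inequality. The weighted inequality of arithmetic and geometric means now gives $P^{1/\kappa}\le\sum_t(e_t/\kappa)y_t$. Summing over the children proves the lemma. ∎

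A triple $T$ is *heavy* if $w_T\ge\eta$.

**Lemma 9.** *For any weights, some slab step or some step on a heavy triple has gain at least $\kappa$.*

*Proof.* Choose a maximal family of pairwise disjoint cores of heavy triples. Suppose that it contains $t$ triples and $k$ pairs. Add the remaining $m=d-3t-2k$ coordinates as singletons. This partitions the coordinates into parts, and every part is the core of an allowed step. Assign multipliers to the parts as follows.

| | triple | pair | singleton |
|---|---|---|---|
| if $m\le k$ | 1 | 1/2 | 1/2 |
| if $m>k$ | 1 | 3/4 | 1/4 |

In both cases the sum of the multipliers is at most $t+(2k+m)/3=d/3$. It is a multiple of $1/4$, so it is at most $\rho$.

Let $S$ be a heavy triple or a set with at least four elements. Say that a part $K$ contributes its multiplier times $\chi_K(S)$ to $S$. We claim that $S$ receives at least one in total. This is clear if $S$ has two coordinates in a part of size three. Otherwise $S$ meets at least two parts.

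If $m\le k$, each of these parts contributes at least $1/2$. If $m>k$, each contributes at least $1/4$, and a pair contributes $3/4$. It remains to consider the case where $m>k$ and $S$ meets no pair. Then its coordinates lie in different parts, which is enough when $|S|\ge4$. If $S$ is a heavy triple, then by maximality its core meets a chosen core. That core has size three, so $S$ receives at least $1/2+1/4+1/4$. This proves the claim.

The triples that are not heavy have total weight at most $2^d\eta$. Hence the sum, over all parts, of the multiplier times the gain is at least $1-2^d\eta$. Some part therefore has gain at least $\kappa$. ∎

**Size of the Tree.** We choose the weights as in the multiplicative weights method. Let $\gamma=1/\lceil\ln^2(1/\tau)\rceil$ and define

$$\Psi(B)=\sum_S\gamma^{-|S|}m_S^{\gamma},\qquad M(B)=\Psi(B)^{1/\gamma},\qquad w_S=\frac{\gamma^{-|S|}m_S^\gamma}{\Psi(B)}.$$

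In every internal node we apply the step given by Lemma 9. Since $x^\gamma$ is subadditive, $M(B)$ is at least the number of conflicts of $B$. At the root, $M=O(n)$.

An orthant with support $S$ in a child $C$ had support $S$, or a proper superset of $S$, in $B$. Thus

$$m_S(C)\le f_S(C)\,m_S+\sum_{S'\supsetneq S}m_{S'}.$$

We use subadditivity again, together with $\gamma^{-|S|}\le\gamma\cdot\gamma^{-|S'|}$ for $S'\supsetneq S$, and get

$$\frac{\Psi(C)}{\Psi(B)}\le\sum_Sw_Sf_S(C)^\gamma+2^d\gamma.$$

For $\tau\le f\le1$ we have $f^\gamma\le1+\gamma\ln f+(\gamma\ln f)^2\le1+\gamma\ln f+\gamma$. So the ratio above is at most $1+\gamma(\ln P(C)+2^d+1)$. It follows that

$$M(C)\le c\,P(C)\,M(B),\tag{2}$$

where $c=e^{2^d+1}$ does not depend on $g$. The weights need not be computed exactly. Replacing $w$ by a rational probability vector within $\ell_1$-distance $1/\ln(1/\tau)$ only multiplies $c$ by $e$.

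We first bound the height. After a slab step on $j$, we have $f_S(C)\le1/g$ for all $S$ that contain $j$, and these sets have total weight at least $\kappa\ge\eta$. After a step on a heavy triple $T$, a child that is not a leaf either meets no orthant with support $T$ or lies in a single slab of a coordinate in $T$. Hence $f_T(C)\le1/g$. In both cases $P(C)\le g^{-\eta}$ for every internal child $C$. For large $g$, inequality (2) gives $M(C)\le g^{-\eta/2}M(B)$. Internal nodes have $M\ge1$, so the height is at most $(2/\eta)\log_gn+O(1)$.

By (2) and Lemma 8, the sum of $M^{1/\kappa}$ grows from one level to the next by a factor of at most $c^{1/\kappa}(\lambda+1)=O(\log^3g)$. The sum over the whole tree is therefore $O(n^{1/\kappa+\delta})$, where $\delta$ tends to zero as $g$ grows. A node has at most $M^{1/\kappa}$ conflicts, every internal node has a conflict, and the degree is constant. So the size of the tree satisfies the same bound.

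The construction takes $O(\log n)$ time per conflict. We choose $\eta$ small enough, then $g$ large enough, and apply Lemma 6.

**Theorem 10.** *For every constant $d\ge5$ and every $\varepsilon>0$, the three problems of Theorem 7 can be solved in $\mathbb{R}^d$ deterministically in $O(n^{\lfloor4d/3\rfloor/4+\varepsilon})$ time. In particular, the time is $O(n^{3/2+\varepsilon})$ in five dimensions.*

## 5 Hardness in Five Dimensions

We reduce triangle counting to the five-dimensional hypervolume problem. Chan [6] reduced triangle detection to Klee's measure problem in $\mathbb{R}^3$. Encoding every interval by two coordinates, as in [5], then leads to six dimensions. We save one dimension by encoding the third vertex of a triangle as a height and testing equality by taking differences. This step was suggested by the lower bounds of Dallant and Iacono [9] for dynamic problems.

**Construction.** Let $G$ be a simple graph with vertex set $[k]$, $m$ edges, and no isolated vertices. List the $L=2m$ ordered pairs of adjacent vertices as $(u_s,h_s)$, $s\in[L]$, sorted by $u_s$. For every vertex $u$, the set $I_u=\{s:u_s=u\}$ is an interval.

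For an interval $I=[a,b]$, put $\langle I\rangle=(b,L+1-a)$. Then $(s,L+1-s)\le\langle I\rangle$ holds coordinatewise exactly when $s\in I$.

For each $e\in\{0,1\}^4$ we form a set $P_e$ of at most $10m$ points, in three groups:

1. $(\langle I_u\rangle,\langle I_v\rangle,k)$ for every ordered pair $u,v$ of adjacent vertices;
2. $(s,L+1-s,L,L,h_s-e_1)$ and $(L,L,s,L+1-s,h_s-e_2)$ for every $s\in[L]$;
3. $(s,L+e_3-s,L,L,k)$ and $(L,L,s,L+e_4-s,k)$ for every $s\in[L]$.

Let $W_e$ be the number of points $x\in[L]^4\times[k]$ such that no $p\in P_e$ satisfies $x\le p$. Then $W_e$ equals $L^4k$ minus the hypervolume of $P_e$.

**Counting Triangles.** We evaluate

$$W=\sum_e(-1)^{e_1+e_2+e_3+e_4}W_e.$$

A point $x$ escapes the third group exactly when $x_1+x_2>L+e_3$ and $x_3+x_4>L+e_4$. So the alternating sum over $e_3$ and $e_4$ keeps only the points $x=(s,L+1-s,t,L+1-t,z)$.

Such a point escapes the first group exactly when $u_s$ and $u_t$ are not adjacent. It escapes the second group for $k-\max(h_s-e_1,h_t-e_2)$ values of $z$. The alternating sum of this number over $e_1$ and $e_2$ is one if $h_s=h_t$, and zero otherwise.

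Hence $W$ counts the triples $(u,v,h)$ in which $u$ and $v$ are neighbors of $h$ and are not adjacent to each other; the case $u=v$ is included. If $G$ has $\Delta$ triangles, then

$$W=\sum_h\deg(h)^2-6\Delta.$$

**Theorem 11.** *Counting the triangles of a graph with $m$ edges reduces in linear time to 16 instances of the five-dimensional hypervolume problem. Each instance has $O(m)$ points with integer coordinates between $0$ and $2m$.*

The best exponent that we know for triangle counting in terms of $m$ is $2\omega/(\omega+1)$ [1]. It is at least $4/3$ for every possible value of the matrix multiplication exponent $\omega$. Furthermore, a combinatorial $O(n^{3/2-\varepsilon})$-time algorithm in five dimensions would detect triangles in $O(k^{3-2\varepsilon})$ time. By [15] it would give a truly subcubic combinatorial algorithm for Boolean matrix multiplication. As usual, "combinatorial" is an informal term for algorithms that avoid fast matrix multiplication, as ours do.

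## 6 Conclusions

The hypervolume indicator can be computed in near-linear time in four dimensions, although the dominated region can have quadratic complexity. In five dimensions the exponent is at most $3/2$, and any smaller exponent would carry over to triangle counting.

Our method gives no improvement when $d$ is a multiple of three, and we have no matching lower bound for any $d\ge6$. The first open case is $d=6$, where the upper bound has exponent $2$ and the conditional lower bound has exponent $3/2$. It also remains open whether $O(n\log n)$ time is possible in four dimensions, and whether fast matrix multiplication helps in five.

## A Summing a Term over a Box

We prove Lemma 1, following the argument of Chan [7].

*Proof.* We first show that summing a term over one variable $x$ gives a sum of $O(1)$ terms in the other variables. Multiply all factors that involve only $x$ into one array $h$, and let $H$ be its array of prefix sums, with $H(0)=0$.

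Every other factor that involves $x$ is a condition on $x$ and one other variable $y$. By monotonicity it has the form $x\ge l(y)$ or $x\le r(y)$. Here $l$ is a monotone array with values in $[1,m+1]$, and $r$ is a monotone array with values in $[0,m]$. These arrays are found by binary search. We also add the constant bounds $x\ge1$ and $x\le m$.

Distinguish cases according to which lower bound $l(y)$ is the largest and which upper bound $r(z)$ is the smallest, breaking ties in a fixed order. There are $O(1)$ cases. Each case, together with the requirement $l(y)\le r(z)$, is a conjunction of comparisons between monotone integer arrays. In this case the sum of $h(x)$ over the admissible values of $x$ is $H(r(z))-H(l(y)-1)$. Multiplying by the conditions of the case and by the factors that do not involve $x$, we obtain two terms. The whole operation takes $O(m\log m)$ time.

Now introduce two new variables $l_i,r_i$ for every variable $x_i$ of $F$. Multiply $F$ by the conditions $l_i\le x_i\le r_i$, and sum out the variables $x_i$ one at a time. The result is a sum of $O(1)$ terms whose value at $(l_i,r_i)_i$ is the sum of $F$ over $\prod_i[l_i,r_i]$. It can be evaluated with $O(1)$ array accesses. ∎
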